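\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Complete curves on K3 moduli]{Admissible Polarizations and
Complete Curves on K3 and Hyperk\"ahler Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a set of degrees of positive density, we prove that the moduli
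space of smooth K3 surfaces with an ample polarization has a
projective compactification whose boundary has codimension two.
Hence a complete curve passes through each of its points, and there
are non-isotrivial smooth projective families of K3 surfaces over
compact curves whose very general fiber has Picard number one. For
suitable polarizations, the same holds in every deformation type of
hyperk\"ahler manifolds with $b_2\geq 5$. We also construct complete
families of polarized K3 surfaces with seven moduli.
\end{abstract}

\subjclass[2020]{Primary: 14J28; Secondary: 14J10, 14J42, 32N15}
\keywords{K3 surface, hyperk\"ahler manifold, moduli space,
complete subvariety}
\maketitle
\tableofcontents

\section{Introduction}

A hyperk\"ahler manifold is a simply connected compact K\"ahler
manifold whose holomorphic two-forms are the multiples of one
symplectic form. Those of dimension two are the K3 surfaces. By a
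polarization we always mean a primitive \emph{ample} class. The
polarized K3 surfaces of degree $2e$ are parametrized by an
irreducible quasi-projective variety $\F^0_{2e}$ of dimension $19$.
We refer to the book of Huybrechts~\cite{H} and the survey of
Markman~\cite{M} for background.

This paper is about the complete subvarieties of these moduli
spaces, or equivalently, about smooth projective families over a
compact base. The model is the moduli space of curves of genus at
least three. Its Satake compactification has a boundary of
codimension two, and so there is a complete curve through any finite
set of its points (see~\cite{HM}). We ask whether the moduli space of
polarized K3 surfaces can have the same property.

If the polarization is only required to be nef and big, there is no
difficulty. The resulting moduli space $\F_{2e}$ has a Baily-Borel
compactification with a one-dimensional boundary. It therefore
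contains complete subvarieties of dimension $17$, and van der Geer
and Katsura~\cite{GK} showed that this is the maximum. However,
$\F^0_{2e}$ is the complement of a divisor in $\F_{2e}$, the
discriminant, and the subvarieties cut out by ample divisors all meet
it.

In~\cite{BKPS}, Borcherds, Katzarkov, Pantev and Shepherd-Barron
found an automorphic form vanishing exactly on the discriminant of
$\F_2$, so that $\F^0_2$ has no complete curve. Such a form does not
exist when $e>1$, as was shown by Nikulin~\cite{N} for infinitely
many $e$ and by Looijenga~\cite{L} in general. The paper~\cite{BKPS}
also gave a complete curve in $\F^0_{28}$, made of Kummer surfaces.
Addressing a question of Benoist~\cite[\S 6.3.4]{B}, Debarre and
Macr\`\i~\cite{DM} extended this construction to all $e\geq 62$ and
to some smaller values, and deduced examples of $\mathrm{K3}^{[n]}$
and generalized Kummer type.

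All of these curves come from complete families of abelian surfaces.
The K3 surfaces on them have Picard number at least $17$, so the
curves are confined to special subvarieties of dimension at most
three. To our knowledge, it was not known for any $e$ whether a
complete curve can pass through a general point of $\F^0_{2e}$. Our
main result answers this question.

\begin{theorem}\label{main}
Assume that $e$ is a positive multiple of
\[
e_0=2^6\cdot 3^3\cdot(5\cdot 7\cdot 11\cdot 13\cdot 17\cdot 19)^2,
\]
and that some prime
$\ell\equiv-1\pmod{8\cdot 3\cdot 5\cdot 7\cdot 11\cdot 13\cdot
17\cdot 19}$ occurs in $e$ with odd exponent. Then $\F^0_{2e}$ has a
normal projective compactification whose boundary has codimension two.

More generally, in every deformation type of hyperk\"ahler manifolds
with $b_2\geq 5$, and for infinitely many degrees, the moduli space
of polarized manifolds has a connected component which admits a normal
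projective compactification with boundary of codimension at least two.
\end{theorem}

The integers $e$ in the theorem have natural density $1/e_0$. For K3
surfaces the codimension is optimal: no compactification of any
$\F^0_{2e}$ has a boundary of smaller dimension
(Proposition~\ref{sharp}).

Our first application is the analogue of the statement on curves
recalled above.

\begin{corollary}\label{curves}
Let $\M$ be one of the moduli spaces, or components, in
Theorem~\ref{main}. Then every finite subset of $\M$ lies on an
irreducible complete curve in $\M$. In particular, every deformation
type of hyperk\"ahler manifolds with $b_2\geq5$ contains a
non-isotrivial smooth projective family over a compact curve whose
very general fiber has Picard number one.
\end{corollary}

No description of the manifolds is used, so the corollary covers the
two types of O'Grady as well as types which are not yet known.

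By~\cite[Theorem 1.1]{BKPS}, the Picard number must jump in a
non-isotrivial complete family of K3 surfaces. Our second application
says that there is no restriction on its generic value, beyond the
obvious bound $19$.

\begin{corollary}\label{picard}
For each $\rho$ with $1\leq\rho\leq19$, there is a non-isotrivial
smooth projective family of K3 surfaces over a compact curve whose
very general fiber has Picard number $\rho$.
\end{corollary}

If large Picard numbers are allowed, one can also go beyond curves.

\begin{theorem}\label{dim}
The space $\F^0_{2e}$ contains a complete subvariety of dimension $6$
for all sufficiently large $e$, and one of dimension $7$ for
infinitely many $e$. In a deformation type of hyperk\"ahler manifolds
with $b_2\geq10$, the moduli space of polarized manifolds contains a
complete subvariety of dimension $\lfloor b_2/2\rfloor-4$ for
infinitely many degrees.
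\end{theorem}

The proof of Theorem~\ref{main} has an analytic part and an
arithmetic part. The analytic part belongs to Looijenga's theory of
compactifications defined by arrangements~\cite{L}, in which the
discriminant is contracted by automorphic forms having poles along
it. What we need from that theory is an estimate of the dimension of
the boundary, Theorem~\ref{A1}, and we give a direct proof of it in
the Appendix. The new point is the arithmetic part. Boundary divisors
can only come from negative semi-definite subspaces of the largest
possible dimension which are spanned by roots and isotropic vectors.
Such a subspace forces the degree to be represented by one of a
limited supply of definite forms in at most three variables. Each of
these forms is anisotropic at some prime, and this lets us exclude
all of them at once by local conditions on the degree.

Theorem~\ref{dim} is simpler, and relies on sublattices which contain
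no vectors of small non-zero square. Such sublattices were used to
avoid walls by Amerik and Verbitsky~\cite{AV4}; compare also~\cite{N}.

Two questions are not answered here. Debarre and Macr\`\i\ consider it
plausible that $\F^0_{2e}$ contains a complete curve for every
$e\geq2$, and we say nothing new about small $e$. Also, the largest
dimension of a complete family of polarized K3 surfaces is only
located between $7$ and $17$.

\section{Period Domains and the Wall Rank}\label{section2}

A lattice is a free abelian group $L$ of finite rank with a
non-degenerate integral symmetric bilinear form $(\ ,\ )$. We write
$v^2=(v,v)$, and $L^\vee\subset L_\Q$ for the dual lattice. The
hyperbolic plane is denoted by $U$, and $E_8$ is taken negative
definite.

Let $L$ have signature $(2,n)$ with $n\geq1$. Let $\D_L$ be one of the
two components of
\[
\{[z]\in\mathbb P(L_\C):\ (z,z)=0,\ (z,\bar z)>0\},
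\]
and let $\Gamma$ be a subgroup of finite index of $O(L)$ which
preserves $\D_L$. By an \emph{arrangement} we mean a
$\Gamma$-invariant set $\Delta\subset L$ such that
$-m\leq\delta^2<0$ for some integer $m$ and all $\delta\in\Delta$. Put
\[
\D_L^\circ=\D_L\setminus\bigcup_{\delta\in\Delta}\delta^\perp.
\]
The hyperplanes $\delta^\perp$ are locally finite in $\D_L$ and form
finitely many orbits. The quotient $\Gamma\backslash\D_L^\circ$ is the
complement of a divisor in the quasi-projective variety
$\Gamma\backslash\D_L$.

\begin{definition}\label{rank}
Let $\Sigma$ be the union of $\Delta$ and the set of non-zero
isotropic vectors of $L$. The wall rank $r(L,\Delta)$ is the largest
dimension of a negative semi-definite subspace of $L_\Q$ which is
spanned by elements of $\Sigma$.
\end{definition}

We always have $r(L,\Delta)\leq n$. By Theorem~\ref{A1}, if the
inequality is strict, then $\Gamma\backslash\D_L^\circ$ has a normal
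projective compactification with boundary of codimension at least two.

Now fix a deformation type of hyperk\"ahler manifolds with
$b=b_2\geq5$. Let $\Lambda$ be the second integral cohomology with
the Beauville-Bogomolov form, which has signature $(3,b-3)$. Fix a
connected component of the moduli space of $\Lambda$-marked manifolds.
It determines the monodromy group $\mathrm{Mon}\subset O(\Lambda)$ and
the $\mathrm{Mon}$-invariant set $\W\subset\Lambda$ of primitive MBM
classes~\cite{AV1}, which we call \emph{wall classes}. If
$h\in\Lambda$ is primitive and $h^2>0$, the marked manifolds on which
$h$ is ample give a connected component $\M_h$ of the coarse moduli
space of polarized manifolds. We use the following known facts.

\begin{theorem}\label{torelli}
With the above notation:
\begin{enumerate}
\item $\mathrm{Mon}$ has finite index in $O(\Lambda)$~\cite{V}.
\item There is an integer $m$ such that $-m\leq\delta^2<0$ for all
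$\delta\in\W$~\cite{AV3}.
\item Let $\Gamma_h$ be the stabilizer of $h$ in $\mathrm{Mon}$, and
endow $h^\perp$ with the arrangement $\W\cap h^\perp$. For the
appropriate choice of the component $\D_{h^\perp}$, the period map is
an isomorphism of varieties
\[
\M_h\cong\Gamma_h\backslash\D^\circ_{h^\perp}.
\]
\end{enumerate}
\end{theorem}

In (3), the period map is an open immersion by the global Torelli
theorem (\cite{V}, \cite[Theorem 1.10]{M}), and its image is given
by~\cite[Theorem 4.9]{AV2}.

\begin{example}
For K3 surfaces, $\Lambda=U^3\oplus E_8^2$, the wall classes are the
roots (the vectors of square $-2$), and $\M_h=\F^0_{2e}$, where
$h^2=2e$.
\end{example}

\begin{remark}\label{family}
The moduli stack is a separated Deligne-Mumford stack of finite type,
so it has a finite surjective cover by a
scheme~\cite[Th\'eor\`eme 16.6]{LMB}. Hence each irreducible complete
subvariety of $\M_h$ is the image of a smooth projective variety of
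the same dimension which carries a smooth projective family.
\end{remark}

We shall also need to restrict to sub-domains. Let $T\subset\Lambda$
be a primitive sublattice of signature $(2,n')$ with $n'\geq1$, and
let $S=T^\perp$. We endow $T$ with the arrangement $\W\cap T$. Let
$\Gamma_T$ be the group of those isometries $g$ of $T$ which preserve
$\D_T$ and for which $g\oplus\mathrm{id}_S$ extends to an element of
$\mathrm{Mon}$. It has finite index in $O(T)$.

\begin{definition}
A vector $h\in S_\R$ with $h^2>0$ is $T$-generic if $(h,u)\neq0$ for
every $u\in S^\vee$ with $-m\leq u^2<0$.
\end{definition}

Since $S$ has exactly one positive direction, the hyperplanes
$u^\perp$ are locally finite in the set of vectors of positive square.
So the $T$-generic vectors form a non-empty open cone.

\begin{lemma}\label{generic}
Let $h\in S$ be primitive and $T$-generic, and choose
$\D_T\subset\D_{h^\perp}$. Then
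$\D_T^\circ\subset\D^\circ_{h^\perp}$. Every complete subvariety of
$\Gamma_T\backslash\D_T^\circ$ maps onto a complete subvariety of
$\M_h$ of the same dimension.
\end{lemma}

{\bf Proof.} Suppose that $\delta\in\W\cap h^\perp$ is orthogonal to a
point of $\D_T$. Write $\delta=\delta_S+\delta_T$ with
$\delta_S\in S^\vee$ and $\delta_T\in T^\vee$. The vector $\delta_T$
is orthogonal to a positive plane in $T_\R$. Hence $\delta_T^2\leq0$
and $\delta_S^2\geq-m$. The vector $\delta_S$ is orthogonal to $h$, so
it is zero or has negative square. As $h$ is $T$-generic, it is zero,
and $\delta\in\W\cap T$. This proves the inclusion.

The induced holomorphic map $\Gamma_T\backslash\D_T^\circ\to\M_h$ has
countable fibers. So it sends a compact analytic set to a compact
analytic set of the same dimension, which is algebraic by Chow's
theorem.

\qed

\section{Admissible Polarizations}\label{section3}

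Let $R\subset\Lambda$ be a negative definite lattice, possibly zero,
which has a basis of wall classes, and let $K=R^\perp$. By Hadamard's
inequality, $|\det R|\leq m^b$. Since $\Lambda/(R\oplus K)$ embeds in
$R^\vee/R$, we get
\[
|\det K|\leq|\det R|\cdot|\det\Lambda|\leq m^b|\det\Lambda|.
\]
We can therefore fix a positive integer $\kappa$ such that
\begin{equation}\label{kappa}
\kappa K^\vee\subset K\quad\text{for all such }R.
\end{equation}
Every prime factor of $\det K$ divides $\kappa$. Let $\kappa_0$ be the
product of the distinct primes dividing $2\kappa$.

\begin{definition}\label{adm}
A primitive vector $h\in\Lambda$ with $h^2>0$ is admissible if
\begin{enumerate}
\item $h^2$ is divisible by $4\kappa\kappa_0$;
\item some prime $\ell\equiv-1\pmod{4\kappa_0}$ occurs in $h^2$ with
odd exponent.
\end{enumerate}
\end{definition}

\begin{example}\label{k3}
For K3 surfaces, $R$ is a sum of lattices of types $A$, $D$, $E$, of
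total rank at most $19$. So $R^\vee/R$ is killed by
\[
\kappa=\mathrm{lcm}(1,\dots,20)
=2^4\cdot3^2\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19.
\]
Since $\Lambda$ is unimodular, $K^\vee/K$ is isomorphic to a
subquotient of $R^\vee/R$, and~\eqref{kappa} holds. We have
$4\kappa\kappa_0=2e_0$. Thus a primitive vector of square $2e$ is
admissible exactly when $e$ is as in Theorem~\ref{main}. By
Dirichlet's theorem, $\sum1/\ell$ diverges over the primes in
condition (2). So that condition fails only for a set of multiples of
$e_0$ of density zero.
\end{example}

\begin{lemma}\label{exist}
The lattice $\Lambda$ contains admissible vectors of arbitrarily large
square.
\end{lemma}

{\bf Proof.} As $\Lambda$ is indefinite of rank at least five, it
contains a primitive isotropic vector $f$, by Meyer's theorem. Extend
$f$ to a basis. After a change of sign, some basis vector $w$
satisfies $(f,w)>0$. Let $A=4\kappa\kappa_0$ and $h=tf+Aw$. Then
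\[
h^2=A\,(2t(f,w)+Aw^2),
\]
and $h$ is primitive if $t\equiv1\pmod A$. Take a prime
$\ell\equiv-1\pmod{4\kappa_0}$ not dividing $(f,w)$. It does not
divide $A$ either. By the Chinese remainder theorem, there are
arbitrarily large $t\equiv1\pmod A$ with
$2t(f,w)+Aw^2\equiv\ell\pmod{\ell^2}$.

\qed

The next proposition is the key step of the paper.

\begin{proposition}\label{key}
Let $n=b-3$. If $h$ is admissible, then
\[
r(h^\perp,\W\cap h^\perp)\leq n-1.
\]
\end{proposition}

{\bf Proof.} Suppose that $V\subset h^\perp\otimes\Q$ is a negative
semi-definite subspace of dimension $n$ spanned by wall classes and
isotropic vectors. Let $J$ be its radical, and let $j=\dim J\leq2$.
Since $V$ is semi-definite, all its isotropic vectors lie in $J$.
Hence there are $n-j$ wall classes in $V$ which give a basis of $V/J$.
They generate a negative definite lattice $R$. Its orthogonal
complement $K$ in $\Lambda$ has signature $(3,j)$ and
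satisfies~\eqref{kappa}. Moreover, $h$ is a primitive vector of $K$,
the space $J$ lies in $K_\Q$, and $h$ is orthogonal to $J$.

\smallskip
\emph{Case $j=0$.} Here $K$ is positive definite of rank three. We
claim that $K\otimes\Q_p$ is isotropic for every prime $p$. If
$p\nmid2\kappa$, this holds because $p$ is odd and $K\otimes\Z_p$ is
unimodular of rank three.

Let $p\mid2\kappa$. As $h$ is primitive, there is a $y\in K^\vee$ with
$(h,y)=1$. By~\eqref{kappa}, $\kappa y^2$ is an integer. Condition (1)
of Definition~\ref{adm} then gives
\[
(h,y)^2-h^2y^2\equiv1\pmod{4\kappa_0}.
\]
The modulus is divisible by $8$ and by $p$, so the left side is a
non-zero square in $\Q_p$. Thus $h$ and $y$ span a hyperbolic plane
over $\Q_p$, and the claim follows.

By the Hilbert reciprocity law, a ternary form over $\Q$ is
anisotropic at an even number of places~\cite[Chapters III, IV]{S}.
But $K$ is anisotropic at the real place only. This is a contradiction.

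\smallskip
\emph{Case $j=1$ or $2$.} Let
\[
K'=(J^\perp\cap K)/(J\cap K).
\]
Then $K_\Q\cong U_\Q^{\,j}\oplus K'_\Q$. So $K'$ is positive definite
of rank $3-j$, and $\det K'$ equals $|\det K|$ up to a rational
square. The image of $h$ in $K'$ has square $h^2$.

Let $\ell$ be the prime in condition (2). It does not divide
$2\kappa$. Hence $K\otimes\Z_\ell$ is unimodular, and so is
$K'\otimes\Z_\ell$. We claim that $K'/\ell K'$ is anisotropic. This is
clear if $j=2$, when the rank is one.

Let $j=1$. Since $\ell\equiv-1\pmod8$, the number $2$ is a square
modulo $\ell$ and $-1$ is not. For an odd prime $p\mid\kappa$,
quadratic reciprocity gives
\[
\Big(\frac p\ell\Big)=(-1)^{\frac{p-1}2}\Big(\frac\ell p\Big)
=(-1)^{\frac{p-1}2}\Big(\frac{-1}p\Big)=1.
\]
Therefore $|\det K|$ and $\det K'$ are non-zero squares modulo $\ell$,
and $-\det K'$ is not a square. This proves the claim.

By the claim, every primitive vector of $K'\otimes\Z_\ell$ has a unit
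as its square. So $\ell$ occurs in $h^2$ with even exponent, contrary
to condition (2).

\qed

The following shows that, for K3 surfaces, the boundary cannot be made
smaller by any other construction.

\begin{proposition}\label{sharp}
The boundary of any projective compactification of $\F^0_{2e}$ has
dimension at least $17$.
\end{proposition}

{\bf Proof.} A normal variety which has a projective compactification
with boundary of codimension at least two carries only constant
regular functions. So the case $e=1$ follows from the fact that
$\F^0_2$ is quasi-affine~\cite[Example 2.1]{BKPS}.

Let $e\geq2$. Write $\Lambda=U\oplus T$ with $T=U^2\oplus E_8^2$, and
take $h\in U$ primitive of square $2e$. Then
$h^\perp=\langle-2e\rangle\oplus T$, so $\D_T$ is not contained in the
hyperplane of any root of $h^\perp$. Let $P$ be the inverse image of
$\F^0_{2e}$ under the finite map $\Gamma_T\backslash\D_T\to\F_{2e}$.
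It is a normal variety of dimension $18$. Since $T$ is unimodular,
\cite[Theorem 1.2]{BKPS} gives an automorphic form of positive weight
on $\D_T$ which vanishes only on the hyperplanes of roots of $T$.
Hence $P$ is quasi-affine.

Suppose that the boundary of a compactification has dimension at most
$16$. Take the closure of the image of $P$ in it, and normalize this
closure in the function field of $P$. We obtain a projective
compactification of $P$ with boundary of codimension at least two,
which is impossible.

\qed

{\bf Proof of Theorem~\ref{main}.} Let $h$ be admissible. By
Theorem~\ref{torelli}, Proposition~\ref{key} and Theorem~\ref{A1}, the
$n$-dimensional variety $\M_h$ has a normal projective
compactification with boundary of dimension at most $n-2$. The
statement on hyperk\"ahler manifolds now follows from
Lemma~\ref{exist}. The statement on K3 surfaces follows from
Example~\ref{k3} and Proposition~\ref{sharp}.

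\qed

{\bf Proof of Corollary~\ref{curves}.} Let $n=\dim\M$. Blow up the
given points in the compactification, and intersect $n-1$ general very
ample divisors on the blow-up. By Bertini's theorem we get an
irreducible curve. It meets each exceptional divisor and is contained
in none of them. It misses the boundary, which has dimension at most
$n-2$. Its image in $\M$ is the required curve.

Now take a point of $\M$ with Picard number one. On a curve through
this point, the Picard number is one outside a countable set. The last
assertion follows from Remark~\ref{family}.

\qed

{\bf Proof of Corollary~\ref{picard}.} Let $h_0$ be an admissible
vector of the K3 lattice. Then $h_0^\perp$ contains
$U^2\oplus E_8^2$, and hence contains $18$ linearly independent roots
which span a negative definite space. Let $R$ be the lattice spanned
by $\rho-1$ of them, and let $T=h_0^\perp\cap R^\perp$. The signature
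of $T$ is $(2,20-\rho)$.

If $V\subset T_\Q$ is negative semi-definite and spanned by roots and
isotropic vectors, then the same is true of $V\oplus R_\Q$. By
Proposition~\ref{key},
\[
r(T,\W\cap T)\leq18-(\rho-1)=\dim\D_T-1.
\]
By Theorem~\ref{A1} and the preceding proof, each point of
$\Gamma_T\backslash\D_T^\circ$ lies on an irreducible complete curve.
(For $\rho=19$, the quotient is itself such a curve.)

Choose a primitive $T$-generic $h\in T^\perp$, and a point of $\D_T$
which is not orthogonal to any non-zero vector of $T$.
Lemma~\ref{generic} gives a complete curve in $\M_h$ through the image
of this point. The Picard lattice contains $T^\perp$ along the whole
curve, and equals $T^\perp$ at the chosen point. Since $T^\perp$ has
rank $\rho$, the corollary follows.

\qed

\begin{remark}
Some arithmetic condition is needed in Proposition~\ref{key}. If
$e\equiv1,2,3,5$ or $6\pmod8$, then $e$ is a sum of three squares with
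no common factor. The polarization can then be taken in
$\langle2\rangle^3\subset U^3$. It is orthogonal to
$\langle-2\rangle^3\oplus E_8^2$, and the wall rank is $19$. For these
$e>1$, we do not know whether a general point of $\F^0_{2e}$ lies on a
complete curve.
\end{remark}

\section{Sublattices without Walls}\label{section4}

In this section we construct the complete families of higher
dimension.

\begin{lemma}\label{nowall}
Let $\Lambda'$ be a lattice of rank at least $2t$ such that
$\Lambda'_\Q$ has a subspace of signature $(2,t-2)$. Then $\Lambda'$
has a primitive sublattice $T$ of signature $(2,t-2)$ which contains
no vector $\delta$ with $-m\leq\delta^2<0$.
\end{lemma}

{\bf Proof.} Choose an odd prime $p>m$ modulo which both $-1$ and
$\det\Lambda'$ are non-zero squares. Then $\Lambda'/p\Lambda'$ has a
totally isotropic subspace of dimension $t$. Lift a basis of it to
$u_1,\dots,u_t\in\Lambda'$, and let $w_1,\dots,w_t\in\Lambda'$ span a
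space of signature $(2,t-2)$. For a large integer $N$, the vectors
$u_i+pNw_i$ generate a lattice of signature $(2,t-2)$ on which the
form is divisible by $p$. Let $T$ be its saturation. The generators
are independent modulo $p$, so the index of their span in $T$ is prime
to $p$. Hence the form on $T$ is divisible by $p$ as well.

\qed

{\bf Proof of Theorem~\ref{dim}.} Let $T\subset\Lambda$ be as in the
lemma, with $t\geq5$. Then $\D_T^\circ=\D_T$. The quotient
$\Gamma_T\backslash\D_T$ has dimension $t-2$, and its Baily-Borel
boundary has dimension at most one~\cite{BB}. Two general hyperplane
sections therefore cut out a complete subvariety of dimension $t-4$.
By Lemma~\ref{generic}, $\M_h$ contains a complete subvariety of this
dimension for every primitive $T$-generic $h\in T^\perp$.

Taking $\Lambda'=\Lambda$ and $t=\lfloor b/2\rfloor$, we obtain the
assertion on hyperk\"ahler manifolds, and dimension $7$ for K3
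surfaces. The degree takes infinitely many values, because the
$T$-generic vectors form an open cone of dimension at least two.

For the remaining assertion, write the K3 lattice as
$U\oplus\Lambda'$, and choose $T\subset\Lambda'$ with $t=10$. Then
$T^\perp=U\oplus S'$, where $S'$ is even and negative definite of rank
$10$. We must find a primitive $T$-generic vector of square $2e$ for
each large $e$.

Let $f,f'$ be the standard isotropic basis of $U$. Fix a rational
$T$-generic vector
\[
\eta=f+\beta f'+v_0,\qquad v_0\in S'_\Q,\quad\beta\notin\Z,
\]
and write $\eta^2=2c$. Let $d$ be a positive integer with
$dv_0\in S'$. A definite rational form in at least four variables
represents every rational number of its sign~\cite[Chapter IV]{S}.
Using this four times, we find a positive integer $\gamma$ and
pairwise orthogonal vectors $u_1,\dots,u_4\in S'\cap v_0^\perp$ with
$u_i^2=-2\gamma^2$.

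By the prime number theorem, we can choose primes $a=a(e)$ such that
$e/a^2\to c$ as $e\to\infty$. Let $v'=\lfloor a/d\rfloor\,dv_0$. For
large $e$ the prime $a$ does not divide $\gamma$, so there is an
integer $x$ with
\[
0\leq x<a,\qquad\tfrac12(v')^2-\gamma^2x\equiv e\pmod a.
\]
Write $x=x_1^2+\dots+x_4^2$ by Lagrange's theorem, and put
\[
v=v'+\sum_{i=1}^4x_iu_i,\qquad a'=\frac{e-\frac12v^2}{a}\in\Z,\qquad
h=af+a'f'+v.
\]
Then $h^2=2e$. Since $|x_i|<\sqrt a$, we have $v/a\to v_0$, and so
$a'/a\to c-\frac12v_0^2=\beta$. Thus $h/a\to\eta$, and $h$ is
$T$-generic for large $e$. As $\beta\notin\Z$, the prime $a$ does not
divide $a'$ for large $e$, and so $h$ is primitive.

\qed

\appendix
\section{Poincar\'e Series and the Boundary}

We return to a lattice $L$ of signature $(2,n)$, a group $\Gamma$ and
an arrangement $\Delta$, as at the beginning of \S\ref{section2}. The
purpose of this Appendix is to prove the following estimate.

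\begin{theorem}\label{A1}
Let $r=r(L,\Delta)$, and assume that $r\leq n-1$. Then
$\Gamma\backslash\D_L^\circ$ is a Zariski open subset of a normal
projective variety in which its complement has dimension at most
$r-1$. If $r=0$, the complement is empty.
\end{theorem}

Compactifications of this kind, their boundary strata, and their
construction by meromorphic automorphic forms are due to
Looijenga~\cite{L}. Since only the dimension of the boundary matters
here, we can do without his blow-ups. We compute the limits of
Poincar\'e series directly, by the geometry of numbers.

Let $\Sigma$ be as in Definition~\ref{rank}. A representative
$z\in L_\C$ of a point of $\D_L$ is \emph{normalized} if
$(z,\bar z)=2$. Its real and imaginary parts are then an orthonormal
basis of a positive plane. The projections of $v\in L_\R$ to this
plane and to its negative definite complement have squares
$|(v,z)|^2$ and $v^2-|(v,z)|^2$. Hence, for $0<\eps\leq1$,
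\[
|v|^2_{z,\eps}=\eps^{-2}|(v,z)|^2+\big(|(v,z)|^2-v^2\big)
\]
defines a Euclidean norm on $L_\R$, and
\begin{equation}\label{cs}
|(v,w)|\leq|v|_{z,1}|w|_{z,1},\qquad
|v|_{z,1}\leq|v|_{z,\eps}\leq\eps^{-1}|v|_{z,1}.
\end{equation}
For normalized $z$, define
\[
\eps(z)=\min\big(\{1\}\cup\{|(v,z)|:v\in\Sigma\}\big).
\]
A vector $v\in\Sigma$ with $|(v,z)|\leq1$ has $|v|^2_{z,1}\leq m+2$,
so locally only finitely many vectors are relevant. Thus $\eps$ is a
continuous $\Gamma$-invariant function on $\D_L$. It is positive
exactly on $\D_L^\circ$, because a non-zero real isotropic vector is
never orthogonal to $z$. For $[z]\in\D_L^\circ$ we write
\[
|v|_z=|v|_{z,\eps(z)},\qquad\tau_z(v)=|(v,z)|/\eps(z),\qquad
\mu=\sqrt{m+2}.
\]

We begin with three lemmas on lattices.

\begin{lemma}\label{A2}
Let $z$ be normalized, with $[z]\in\D_L^\circ$.
\begin{enumerate}
\item $|v|_z\geq1$ for all non-zero $v\in L$.
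\item $1\leq\tau_z(v)\leq|v|_z\leq\mu\,\tau_z(v)$ for all $v\in\Sigma$.
\item There is a constant $C\geq1$, depending only on $n$ and $m$,
such that for $k\geq n+3$ and $A\geq1$,
\[
\sum_{v\in\Sigma,\ \tau_z(v)\geq A}\tau_z(v)^{-k}\leq C/A.
\]
\end{enumerate}
\end{lemma}

{\bf Proof.} For $v\in\Sigma$ we have $\tau_z(v)\geq1$ and
$\tau_z(v)^2\leq|v|_z^2\leq2\tau_z(v)^2+m$. This gives (2), and also
(1) for isotropic $v$. If $v$ is not isotropic, then
$|v|_z^2\geq|v^2|\geq1$ by~\eqref{cs}.

By (1) and a comparison of volumes, a ball of radius $B$ contains at
most $(2B+1)^{n+2}$ points of $L$. So, by (2), the vectors of $\Sigma$
with $2^iA\leq\tau_z(v)<2^{i+1}A$ contribute at most
$(5\mu)^{n+2}(2^iA)^{-1}$ to the sum in (3). Summing over $i\geq0$
proves (3).

\qed

\begin{lemma}\label{A3}
Let $Q$ be a symmetric integral $s\times s$ matrix, possibly singular.
The tuples $(v_1,\dots,v_s)$ which have Gram matrix $Q$ and are a
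basis of a primitive subgroup of $L$ form finitely many
$\Gamma$-orbits.
\end{lemma}

{\bf Proof.} If $Q$ is non-singular, this is the classical finiteness
of the number of classes of representations of $Q$ by $L$, and
primitivity is not needed (see~\cite[Theorem 6.9]{BH}).

In general, after a change of basis depending only on $Q$, we may
assume that $v_1,\dots,v_j$ span the radical. Let $d=|\det L|$. By
primitivity, and since $dL^\vee\subset L$, there are
$w_1,\dots,w_j\in L$ with $(w_\alpha,v_\alpha)=d$ and
$(w_\alpha,v_i)=0$ for $i\neq\alpha$. Adding integral combinations of
$v_1,\dots,v_j$ to the $w_\alpha$ preserves these equations, and
allows us to arrange $|(w_\alpha,w_\beta)|\leq2d$. The Gram matrix of
$(v_1,\dots,v_s,w_1,\dots,w_j)$ is then non-singular and belongs to a
finite set. So the first case applies.

\qed

\begin{lemma}\label{A4}
For $c>0$, the set $\{\eps\geq c\}\subset\D_L^\circ$ is compact modulo
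$\Gamma$.
\end{lemma}

{\bf Proof.} Let $z_\nu$ be a normalized sequence in this set.
By~\eqref{cs} and Lemma~\ref{A2}, $|v|_{z_\nu,1}\geq c$ for all
non-zero $v\in L$. The covolume of $L$ for this norm is
$|\det L|^{1/2}$. By Minkowski's reduction theory, $L$ has bases whose
norms are bounded independently of $\nu$. Their Gram matrices are
bounded, by~\eqref{cs}. By Lemma~\ref{A3}, after passing to a
subsequence and moving the $z_\nu$ by $\Gamma$, we may assume that the
basis is fixed. The products of $z_\nu$ with the basis vectors are
then bounded. So a subsequence converges, and its limit is normalized
and satisfies $\eps\geq c$.

\qed

Fix an integer $N\geq\mu(2C+1)$, and let $\Gamma'$ be the kernel of
the action of $\Gamma$ on $L/NL$. It is a torsion-free normal subgroup
of finite index, and the last two lemmas hold for it as well. For
$k\geq n+3$ and $a\in L/NL$, define
\[
F_a(z)=\sum_{v\in\Sigma,\ v\equiv a}(v,z)^{-k},\qquad F=(F_a)_a.
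\]
Since $2|(v,z)|^2\geq|v|^2_{z,1}-m$ for normalized $z$, the series
converges normally near each point of the cone over $\D_L$, once
finitely many terms are removed. So $F_a$ is meromorphic on this cone,
holomorphic over $\D_L^\circ$, and homogeneous of degree $-k$. It is
invariant under $\Gamma'$, and $\Gamma$ permutes the $F_a$.

Suppose that $z$ is normalized and $0<\eps(z)<1$. Take $v_0\in\Sigma$
with $\tau_z(v_0)=1$. If $v\in\Sigma$ is different from $v_0$ and
congruent to it modulo $NL$, then Lemma~\ref{A2} gives
\[
N\leq|v-v_0|_z\leq\mu(\tau_z(v)+1).
\]
So $\tau_z(v)\geq2C$, and by Lemma~\ref{A2}(3),
\begin{equation}\label{nonzero}
\max_a\ \eps(z)^k|F_a(z)|\geq\tfrac12.
\end{equation}

Next we describe the possible limits of $\eps^kF$. Let $M\subset L$ be
a non-zero primitive subgroup such that $M_\Q$ is negative
semi-definite and spanned by elements of $\Sigma$. There are countably
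many such $M$, and each has rank at most $r$. Fix any norm $|\cdot|$
on $M_\R$, and put
\[
\Omega_M=\Big\{\zeta\in\mathrm{Hom}(M,\C):\
\inf_{v\in\Sigma\cap M}|\zeta(v)|/|v|>0\Big\}.
\]
This is an open cone, independent of the norm. As $k>r$, the series
\[
\Phi_{M,a}(\zeta)=\sum_{v\in\Sigma\cap M,\ v\equiv a}\zeta(v)^{-k}
\]
converge locally uniformly on $\Omega_M$. They define a holomorphic
map $\Phi_M=(\Phi_{M,a})_a$, which is homogeneous of degree $-k$.

\begin{lemma}\label{A5}
Let $z_\nu$ be a normalized sequence over $\D_L^\circ$ with
$\eps_\nu=\eps(z_\nu)\to0$. Then a subsequence of
$\eps_\nu^kF(z_\nu)$ converges to a non-zero vector of the form
$\Phi_M(\zeta)$, with $\zeta\in\Omega_M$.
\end{lemma}

{\bf Proof.} Write $\tau_\nu$ and $|\cdot|_\nu$ for $\tau_{z_\nu}$ and
$|\cdot|_{z_\nu}$. Let $s$ be the largest integer such that, along
some subsequence, one can choose for each $\nu$ a set of $s$ linearly
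independent vectors in $\Sigma$ on which $\tau_\nu$ is bounded
independently of $\nu$. We have $s\geq1$. Pass to such a subsequence,
and let $M_\nu$ be the intersection of $L$ with the span of the chosen
vectors.

These vectors have bounded norm $|\cdot|_\nu$, by Lemma~\ref{A2}(2). A
Euclidean lattice of rank $s$ which contains $s$ independent vectors
of norm at most $B$ has a basis of vectors of norm at most $sB$. So
the $M_\nu$ have bases of bounded norm, and by~\eqref{cs} their Gram
matrices are bounded. Moving $z_\nu$ by $\Gamma'$ changes neither
$\eps_\nu$ nor $F(z_\nu)$. Hence, by Lemma~\ref{A3}, after passing to
a subsequence we may assume that $M_\nu=M$ and its basis are
independent of $\nu$.

For each $v\in M$, the norms $|v|_\nu$ are now bounded. Therefore
\[
v^2\leq|(v,z_\nu)|^2\leq\eps_\nu^2|v|_\nu^2\to0.
\]
So $M$ is negative semi-definite, and it is one of the subgroups
considered above.

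Passing to a subsequence again, we may assume that the linear forms
$\zeta_\nu=\eps_\nu^{-1}(\,\cdot\,,z_\nu)$ on $M$ converge to a form
$\zeta$, and that the quadratic forms $|\cdot|_\nu^2$ on $M_\R$
converge to a form $|\cdot|_\infty^2$. The latter is at least $1$ on
$M\setminus\{0\}$, so it is positive definite by Minkowski's convex
body theorem. By Lemma~\ref{A2}(2), for large $\nu$ we have
\[
|\zeta_\nu(v)|\geq\frac{|v|_\nu}{\mu}\geq\frac{|v|_\infty}{2\mu}
\qquad\text{for all }v\in\Sigma\cap M.
\]
Thus $\zeta\in\Omega_M$. By dominated convergence, the part of
$\eps_\nu^kF(z_\nu)$ coming from $\Sigma\cap M$ tends to
$\Phi_M(\zeta)$.

By the maximality of $s$, the infimum of $\tau_\nu$ on
$\Sigma\setminus M$ tends to infinity. So the remaining part tends to
zero, by Lemma~\ref{A2}(3). The limit is non-zero by~\eqref{nonzero}.

\qed

{\bf Proof of Theorem~\ref{A1}.} If $r=0$, then $\Sigma$ is empty. The
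quotient is compact by Lemma~\ref{A4}, and it is projective
by~\cite{BB}. So we assume that $r\geq1$.

Let $X=\Gamma'\backslash\D_L$ and
$X^\circ=\Gamma'\backslash\D_L^\circ$. The Baily-Borel
compactification $X^*$ of $X$ is normal and projective. Its boundary
strata correspond to the orbits of rational isotropic subspaces, a
subspace of dimension $i$ giving a stratum of dimension $i-1$
(\cite{BB}, \cite[\S2]{L}). Such a subspace is spanned by elements of
$\Sigma$, so $i\leq r\leq n-1$. Hence $X^*\setminus X$ has codimension
at least two.

The automorphic line bundle is ample on $X^*$. So we can choose
$k\geq n+3$ such that a basis $G=(G_0,\dots,G_q)$ of the cusp forms of
weight $k$ for $\Gamma'$ embeds $X$ as a locally closed subvariety of
$\mathbb P^q$. We view the $G_i$ as functions of degree $-k$ on the
cone over $\D_L$. The Petersson norm of a cusp form is bounded; that
is, the $G_i$ are bounded on normalized vectors.

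The quotients $F_a/G_i$ are meromorphic functions on $X$. By Levi's
extension theorem they are meromorphic on $X^*$, hence rational.
Therefore
\[
\varphi=[G:F]
\]
is an algebraic morphism from $X^\circ$ to a projective space. It is a
locally closed embedding, because $[G]$ is one. Let $Y$ be the closure
of its image, which is the same in the Zariski and the classical
topologies.

Let $y\in Y\setminus\varphi(X^\circ)$. Then $y=\lim\varphi(z_\nu)$ for
a normalized sequence with no accumulation point in $X^\circ$. By
Lemma~\ref{A4}, $\eps(z_\nu)\to0$, and so
$\eps(z_\nu)^kG(z_\nu)\to0$. By Lemma~\ref{A5},
\[
y=[0:\Phi_M(\zeta)]
\]
for some $M$ and some $\zeta\in\Omega_M$ with $\Phi_M(\zeta)\neq0$.
The right side depends only on the image of $\zeta$ in
$\mathbb P(\mathrm{Hom}(M,\C))$. Thus the algebraic set
$Y\setminus\varphi(X^\circ)$ is covered by countably many holomorphic
images of complex manifolds of dimension at most $r-1$. Its Hausdorff
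dimension is then at most $2(r-1)$, so its complex dimension is at
most $r-1$.

Finally, the finite group $\Gamma/\Gamma'$ acts linearly on the
coordinates, and $\varphi$ is equivariant. The quotient of the
normalization of $Y$ by this group is the required compactification
of $\Gamma\backslash\D_L^\circ$.

\qed

\begin{thebibliography}{99}

\bibitem{AV1} E. Amerik and M. Verbitsky, \emph{Rational curves on
hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015), 13009--13045.

\bibitem{AV2} E. Amerik and M. Verbitsky, \emph{Teichm\"uller space
for hyperk\"ahler and symplectic structures}, J. Geom. Phys. 97
(2015), 44--50.

\bibitem{AV4} E. Amerik and M. Verbitsky, \emph{Construction of
automorphisms of hyperk\"ahler manifolds}, Compos. Math. 153 (2017),
1610--1621.

\bibitem{AV3} E. Amerik and M. Verbitsky, \emph{Collections of orbits
of hyperplane type in homogeneous spaces, homogeneous dynamics, and
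hyperk\"ahler geometry}, Int. Math. Res. Not. (2020), 25--38.

\bibitem{BB} W. L. Baily and A. Borel, \emph{Compactification of
arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84
(1966), 442--528.

\bibitem{B} O. Benoist, \emph{Espaces de modules d'intersections
compl\`etes lisses}, Ph.D. thesis, Universit\'e Paris 7, 2012.

\bibitem{BKPS} R. E. Borcherds, L. Katzarkov, T. Pantev and N. I.
Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7
(1998), 183--193.

\bibitem{BH} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups
of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem{DM} O. Debarre and E. Macr\`\i, \emph{Complete curves in the
moduli space of polarized K3 surfaces and hyper-K\"ahler manifolds},
arXiv:2108.00429.

\bibitem{GK} G. van der Geer and T. Katsura, \emph{Note on
tautological classes of moduli of K3 surfaces}, Mosc. Math. J. 5
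(2005), 775--779.

\bibitem{HM} J. Harris and I. Morrison, \emph{Moduli of curves},
Graduate Texts in Mathematics 187, Springer, 1998.

\bibitem{H} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge
University Press, 2016.

\bibitem{LMB} G. Laumon and L. Moret-Bailly, \emph{Champs
alg\'ebriques}, Springer, 2000.

\bibitem{L} E. Looijenga, \emph{Compactifications defined by
arrangements, II: Locally symmetric varieties of type IV}, Duke Math.
J. 119 (2003), 527--588.

\bibitem{M} E. Markman, \emph{A survey of Torelli and monodromy
results for holomorphic-symplectic varieties}, in Complex and
differential geometry, Springer Proc. Math. 8, 2011, 257--322.

\bibitem{N} V. V. Nikulin, \emph{The remark on discriminants of K3
surfaces moduli as sets of zeros of automorphic forms},
arXiv:alg-geom/9512018.

\bibitem{S} J.-P. Serre, \emph{A course in arithmetic}, Graduate Texts
in Mathematics 7, Springer, 1973.

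\bibitem{V} M. Verbitsky, \emph{Mapping class group and a global
Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162
(2013), 2929--2986; erratum, ibid. 169 (2020), 1037--1038.

\end{thebibliography}

\end{document}
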